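\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\SL}{\mathop{\mathrm{SL}}\nolimits}
\newcommand{\Orth}{\mathop{\mathrm{O}}\nolimits}
\newcommand{\pr}{\mathop{\mathrm{pr}}\nolimits}
\newcommand{\Av}{\mathop{\mathrm{Av}}\nolimits}
\newcommand{\mult}{\mathop{\mathrm{mult}}\nolimits}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}

\begin{document}

\title{The least weight and the simplest divisor\\ of a holomorphic Borcherds product}
\author{Claude}
\date{Autonomous unpublished manuscript}
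\maketitle

\begin{abstract}
We prove that the least weight of a holomorphic Borcherds product on
$\Orth(n,2)$, taken over all lattices and all arithmetic groups, grows
exponentially. For large $n$ it lies between $1.165^n$ and $1.194^n$.
We also prove that the normalized inner products of the vectors defining
the divisor meet every closed interval of length $12/(n-2)$, and we find all
forms for which this bound is attained. This characterizes the dimension $26$
and the Borcherds form $\Phi_{12}$ by the angles between the components
of the divisor alone.
\end{abstract}

\section*{Introduction: special modular forms}

The Igusa form $\Delta_5$ is a Siegel modular form of genus $2$ whose zeros
are the translates of the diagonal. Gritsenko and Cl\'ery \cite{GC} showed that
the Hecke subgroups of the paramodular groups carry exactly eight forms with
this simplest divisor. These dd-modular forms are Borcherds products on
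$\Orth(3,2)$, and their weights lie between $1/2$ and $5$.
The best known relative of $\Delta_5$ in higher dimension is the Borcherds form
$\Phi_{12}$ of weight $12$ on $\Orth(26,2)$ (see \cite{B1}).
The applications of such functions rest on two properties. A simple divisor
gives a Lorentzian Kac--Moody algebra (see \cite{GN}), and a cusp form of weight
at most $n$ gives pluricanonical forms on a modular variety of dimension $n$
(see \cite{GHS1}). The list of \cite{GC} shows that one can lower the weight by
changing the lattice and raising the level. This leads to the following question:
{\it how small can the weight of a holomorphic Borcherds product on $\Orth(n,2)$
be, and how simple can its divisor be, if all lattices and all levels are allowed?}

Let $V$ be a rational quadratic space of signature $(n,2)$ with $n\ge3$.
We consider holomorphic modular forms of integral or half-integral weight for
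arbitrary arithmetic subgroups of $\Orth^+(V)$, with a character or a multiplier
system of finite order. Following \cite{WW} we call a non-constant form a
{\bf special modular form} if all components of its divisor are rational
quadratic divisors $v^\perp$, where $v\in V$ and $v^2>0$.
Every non-constant holomorphic Borcherds product is special.

\begin{theorem}\label{weight}
Let $k(n)$ be the least weight of a special modular form in signature $(n,2)$.
Then
$$
\frac1{30}\,n^{-5/2}\Bigl(\frac e2\Bigr)^{n/2}<k(n)<21\cdot 1.1931^{\,n}.
$$
In particular, if $n\ge135$, there is no non-constant holomorphic Borcherds
product of weight at most $n$ for any arithmetic group.
\end{theorem}

Here $\sqrt{e/2}=1.1658\ldots$\,. The upper bound comes from the Borcherds
product $B_j$ of $\Delta^{-j}$ on the even unimodular lattice of signature
$(24j+2,2)$, where $\Delta=\eta^{24}$. Thus $B_1=\Phi_{12}$.
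We do not determine the exact rate of growth of $k(n)$.
For the divisor we obtain a sharp answer, and the extremal forms are again
the $B_j$. Put
$$
\Sigma(F)=\Bigl\{\frac{(v,v')}{\sqrt{v^2\,v'^2}}\ :\
F\text{ vanishes on }v^\perp\text{ and on }v'^\perp\Bigr\}.
$$
The elements of $\Sigma(F)$ in $(-1,1)$ are the cosines of the angles at which
components of the divisor meet. We regard the divisor as simple if $\Sigma(F)$
has long gaps. For example, $\Sigma(\Delta_5)$ consists of odd integers and
$\Sigma(\Phi_{12})=\frac12\ZZ$.

\begin{theorem}\label{gap}
Assume that $V$ contains an isotropic plane, as it always does for $n\ge5$.
Let $F$ be a special modular form. Then $\Sigma(F)$ meets every closed interval
of length $12/(n-2)$. It misses an open interval of this length if and only if
$n=24j+2$ and, after a rescaling of the quadratic form, $F$ is a constant
multiple of a power of $B_j$ for an even unimodular lattice in $V$.
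\end{theorem}

\begin{corollary}\label{26}
Suppose that the components of the divisor of a special modular form $F$ meet
only at angles in $\pi\QQ$. Then $n\le26$. If $n=26$, then $F$ is a constant
multiple of a power of $\Phi_{12}$.
\end{corollary}

Every non-constant modular form has weight at least $n/2-1$, the singular weight.
Borcherds \cite[\S17]{B1} asked whether products of singular weight exist for
$n>26$. Scheithauer \cite{Sch} bounded the signature of such products for lattices
of prime level with a given discriminant group. Wang and Williams \cite{WW}
answered the question in the negative. They used the Laplace equation, which holds
only in singular weight, to reduce it to Wang's classification \cite{W} of
reflective modular forms of large signature. See \cite{SWW} for the products of
singular weight on lattices containing two hyperbolic planes, and \cite{Ma},
\cite{LW} for finiteness theorems on reflective forms. To our knowledge, the best
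previous lower bound for large $n$ was the inequality $k(n)>n/2-1$ of \cite{WW}.
For reflective forms the bound $n\le 26$, with a uniqueness statement for $n=26$,
is in \cite{W}. Corollary \ref{26} assumes neither a root lattice nor any
invariance under reflections.

The weight of a Borcherds product is usually computed from the coefficients of an
Eisenstein series (see \cite{BK}). These coefficients become small when the
discriminant grows, which makes a uniform estimate difficult. We start instead
from a remark in \cite[\S3]{GC}: the Jacobi form of weight $0$ which defines a
Borcherds product is, up to sign, the quotient of its first two Fourier--Jacobi
coefficients. This quotient makes sense for every special form of every level.

There are three sections. In \S1 we relate the polar part of this quotient to the
divisor and to the weight. In \S2 we prove an uncertainty principle for Jacobi
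forms of weight $0$ and arbitrary level (Theorem \ref{uncertainty}), and we deduce
Theorem \ref{weight}. In \S3 we prove Theorem \ref{gap} with the help of the
densest packing of horodiscs in the hyperbolic plane.

\section{Special modular forms at a one-dimensional cusp}

From now on $J\subset V$ is an isotropic plane. We put
$$
r=n-2,\qquad w=r/2,\qquad \ee(x)=e^{2\pi ix},\qquad q=\ee(\tau).
$$
We can write $V=\QQ^4\oplus K$ with $K$ positive definite of dimension $r$, so that
$$
v=(c,a,l,b,d),\qquad l\in K,\qquad v^2=l^2-2ab+2cd,
$$
and $J$ is given by $c=b=0$, $l=0$. Put $\pr(v)=(c,b)$. The kernel of $\pr$ is
$J^\perp$. The symmetric domain consists of the points
$Z=(\tau,z,\omega)\in\HH\times K_\CC\times\HH$ with $Q(Y)>0$, where $Y=\Im Z$ and
$Q(Z)=\tau\omega-z^2/2$. We write $y=\Im\tau$ and denote by $\Omega$ the cone of all
such $Y$. For $\alpha=(a,l,b)$ put $\alpha^2=l^2-2ab$ and
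$\alpha(Z)=a\tau+(l,z)+b\omega$. The divisor orthogonal to $v=(c,\alpha,d)$ has the
equation
$$
c\,Q(Z)+\alpha(Z)+d=0.
$$
We call it {\it vertical} if $\pr(v)=0$, that is, if the equation does not involve
$\omega$.

The real translations of $\omega$ act on vectors by
$v\mapsto v^t=(c,a+ct,l,b,d+bt)$, and
\begin{equation}\label{shift}
(v^t,v')=(v,v')-t\det(\pr(v),\pr(v')).
\end{equation}
A matrix $\gamma\in\SL_2(\RR)$ with bottom row $p=(p_1,p_2)$ acts by
\begin{equation}\label{SL2}
\gamma Z=\Bigl(\gamma\tau,\ \frac z{p_1\tau+p_2},\
\omega-\frac{p_1z^2}{2(p_1\tau+p_2)}\Bigr).
\end{equation}
It preserves $Q(Y)/y$ and the component $l$ of a vector, and it takes vectors with
$\pr(v)=bp$ to vectors with $\pr(v)=(0,b)$. For $\alpha=(a,l,1)$ and $u\in K_\RR$
we have
\begin{equation}\label{sphere}
\alpha\bigl(1,u,\tfrac12u^2+\lambda\bigr)=\lambda+\tfrac12\bigl((l+u)^2-\alpha^2\bigr).
\end{equation}
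If $v^2=1$ and $\pr(v)\ne0$, then
\begin{equation}\label{height}
Q(Y)\le\frac{y^2}{2|c\tau+b|^2}\qquad\text{on } v^\perp.
\end{equation}
Indeed, (\ref{SL2}) reduces this to the case $c=0$, where it follows from
(\ref{sphere}).

Let $F$ be a special modular form of weight $k$ for a group $\Gamma$, and let
$\mult(v)$ be its order along $v^\perp$. A {\it normal} of $F$ is a vector
$v\in V_\RR$ with $v^2=1$ and $\mult(v)>0$. Normals exist by the Koecher principle.
They span $V_\RR$ because $\Gamma$ acts irreducibly, so not all of them are vertical.
They form finitely many $\Gamma$-orbits, hence they lie in a finite union of real
multiples of a lattice in $V$. In particular $\Sigma(F)$ is closed and discrete,
and the non-zero values of $c$ and of $\pr(v)$ on normals are bounded away from $0$.

For a rational $\alpha$ with $\alpha^2>0$ let $\mu_\alpha$ be the measure on $\RR$
with mass $\mult(0,\alpha,d)$ at each point $d$. It is non-negative, locally finite
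and periodic. If $A$ is a period, its Fourier coefficients are
$$
\hat\mu_\alpha(t)=\frac1A\sum_{d\bmod A}\mult(0,\alpha,d)\,\ee(td)
\qquad(t\in A^{-1}\ZZ),
$$
and we put $\hat\mu_\alpha(t)=0$ for all other $t$. The hyperplanes $\alpha(Y)=0$
with $\mu_\alpha\ne0$ are called {\it walls}. They are locally finite in $\Omega$ and
divide it into convex {\it chambers}. By (\ref{height}) there is a constant $Q_0$
such that $F$ has no zeros with $Q(Y)>Q_0$ and $Y$ in a chamber $W$. On this convex
tube we have a Fourier expansion
\begin{equation}\label{log}
\log F(Z)=2\pi i\,\rho_W(Z)+\sum_\beta c_W(\beta)\,\ee(\beta(Z)),
\end{equation}
where $\rho_W$ and $\beta$ are rational linear forms. The next lemma is a local form
of the product expansion (compare \cite{Br}, \cite{BF} and \cite{Lo}).

\begin{lemma}\label{product}
{\rm (i)} We have $\rho_W\ge0$ on $W$, and $c_W(\beta)=0$ unless $\beta\ge0$ on $W$.

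{\rm (ii)} If $W$ and $W'$ are adjacent along the wall $\alpha=0$ and $\alpha>0$ on
$W$, then $\rho_{W'}=\rho_W+\hat\mu_\alpha(0)\,\alpha$.

{\rm (iii)} If $\alpha^2>0$, $\alpha>0$ on $W$ and $t>0$, then
$c_W(t\alpha)=-\hat\mu_\alpha(t)/t$.
\end{lemma}

\begin{proof}
Fix $Y\in W$ and let $\Im Z=\lambda Y$ with $\lambda\to\infty$. By the Koecher
principle $F$ stays bounded. The mean of $\log|F|$ over $\Re Z$ is
$-2\pi\lambda\rho_W(Y)+\Re c_W(0)$. Hence $\rho_W(Y)\ge0$, and the mean of
$|\log|F||$ is $O(\lambda)$. Therefore the Fourier coefficient
$$
c_W(\beta)e^{-2\pi\lambda\beta(Y)}+\overline{c_W(-\beta)}\,e^{2\pi\lambda\beta(Y)}
$$
of $2\log|F|$ is $O(\lambda)$. This proves (i).

In the situation of (ii) put
$P=\prod_{d\bmod A}\bigl(1-\ee((\alpha(Z)+d)/A)\bigr)^{\mult(0,\alpha,d)}$.
Over $W$ and over $W'$ the function $\log P$ equals respectively
$$
-\sum_{t>0}\frac{\hat\mu_\alpha(t)}t\,\ee(t\alpha(Z)),\qquad
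\text{const}+2\pi i\,\hat\mu_\alpha(0)\alpha(Z)
-\sum_{t>0}\frac{\hat\mu_\alpha(-t)}t\,\ee(-t\alpha(Z)).
$$
Take a small ball around a general point of the common face with $Q(Y)>Q_0$.
Over this ball $F/P$ is holomorphic and has no zeros, so $\log(F/P)$ has one Fourier
expansion valid on both sides. This gives (ii). It also shows that
$c_W(\beta)=c_{W'}(\beta)$ for $\beta\notin\QQ\alpha$, and that
$c_W(t\alpha)+\hat\mu_\alpha(t)/t=c_{W'}(t\alpha)$ for $t>0$. The last coefficient
vanishes by (i).

Thus, for any $\alpha$, the number $c_W(t\alpha)$ can change only when $W$ crosses
the hyperplane $\alpha=0$. If this hyperplane is a wall, we get (iii). If it is not
a wall, then $c_W(t\alpha)$ is independent of $W$. It is then zero by (i), because
$\alpha$ takes negative values on $\Omega$.
\end{proof}

The first non-zero Fourier--Jacobi coefficient of $F$ will be denoted by $\Theta$.
There is a second one, since $F$ has non-vertical zeros. So
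\begin{equation}\label{FJ}
F(Z)=\Theta(\tau,z)\,\ee(C\omega)\bigl(1-\phi(\tau,z)\,\ee(t_0\omega)+\dots\bigr),
\qquad \phi\ne0,\quad t_0\in\QQ_{>0}.
\end{equation}
We multiply the quadratic form and the coordinate $\omega$ by $t_0$. This changes
neither $k$ nor $\Sigma(F)$, and we obtain the {\it normalization} $t_0=1$.
We assume it from now on.

\begin{proposition}\label{spectral}
The function $\phi$ is holomorphic on $\HH\times K_\CC$. Let $\alpha=(a,l,1)$ and
$\alpha^2>0$. Then $\hat\mu_\alpha(t)=0$ for $0<|t|<1$, and $\hat\mu_\alpha(1)$ is
the coefficient of $\ee(a\tau+(l,z))$ in $\phi$.
\end{proposition}

\begin{proof}
For a suitable $A$ the function $F\,\ee(-C\omega)$ is holomorphic in $\tau$, $z$ and
$\zeta=\ee(\omega/A)$, and it equals $\Theta$ for $\zeta=0$. By (\ref{height}) its
divisor near any point with $\zeta=0$ has only vertical components. Locally it is
therefore a unit times a function of $(\tau,z)$, hence a unit times $\Theta$.
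So $\phi$ is holomorphic.

For almost every $u\in K_\RR$ the points $(1,u,\frac12u^2+\lambda)$ with large
$\lambda$ lie in one chamber $W(u)$. Compare the logarithm of (\ref{FJ}) with
(\ref{log}) for $W=W(u)$ and use Lemma \ref{product}(iii).
\end{proof}

We combine this gap in the spectrum with the positivity of $\mu_\alpha$.
The following lemma is classical; the test function is of the type used in \cite{Lg}.

\begin{lemma}\label{comb}
Let $\mu\ne0$ be a non-negative periodic measure with $\hat\mu(t)=0$ for $0<|t|<1$.
Then its support meets every closed interval of length $1$. If the support misses an
open interval of length $1$, then $\mu$ consists of equal masses at the points of a
coset of $\ZZ$.
\end{lemma}

\begin{proof}
The second claim implies the first. Assume that the support misses
$(-\frac12,\frac12)$, and put $g(x)=\cos^2(\pi x)/(1-4x^2)$. This function is
integrable and entire of exponential type $2\pi$, so its Fourier transform vanishes
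for $|t|\ge1$. Poisson summation gives $\int g\,dx=\sum_{x\in1/2+\ZZ}g(x)=0$ and
$\int g\,d\mu=\hat\mu(0)\int g\,dx=0$. For $|x|\ge\frac12$ we have $g(x)\le0$, with
equality only on $\frac12+\ZZ$. So $\mu$ is supported on $\frac12+\ZZ$. Its masses
form a periodic sequence whose non-trivial Fourier coefficients vanish.
\end{proof}

The masses of $\mu_\alpha$ are integers. Therefore
\begin{equation}\label{density}
\hat\mu_\alpha(0)\ge1\qquad\text{if }\alpha=(a,l,1)\text{ and }\mu_\alpha\ne0.
\end{equation}
This bound does not depend on the level.

The function $\phi\,\ee(\omega)$ is invariant under a subgroup $\Gamma_1$ of finite
index in $\SL_2(\ZZ)$ and under the Heisenberg translations by $L\tau+L$ for some
even lattice $L\subset K$ of full rank. Put $D=L^\vee/L$. We have the theta
decomposition
$$
\phi=\sum_{\nu\in D}h_\nu(\tau)\theta_\nu(\tau,z),\qquad
\theta_\nu=\sum_{l\in\nu+L}\ee\bigl(\tfrac12l^2\tau+(l,z)\bigr).
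$$
Let $\cP$ be the set of primitive vectors of $\ZZ^2$. For $p\in\cP$ choose
$\gamma_p\in\SL_2(\ZZ)$ with bottom row $p$, and put $\tau_p=\gamma_p\tau$ and
$y_p=\Im\tau_p$. The formula $F_p(\gamma_pZ)=(p_1\tau+p_2)^kF(Z)$ defines a special
form for a conjugate group, again with $t_0=1$. We denote the corresponding functions
by $\phi_p$ and $h_{p,\nu}$. The vector $h=(h_\nu)\in\CC^D$ satisfies
\begin{equation}\label{bases}
h(\tau)=(p_1\tau+p_2)^w\sum_{\nu\in D}h_{p,\nu}(\tau_p)\,\delta_{p,\nu}.
\end{equation}
Here the $\delta_{p,\nu}$ are the rows of the unitary matrix by which $\gamma_p$ acts
on the theta-series. For fixed $p$ they form an orthonormal basis of $\CC^D$.
If an element of $\SL_2(\ZZ)$ has lower left entry $c\ne0$, then each entry of its
matrix is $|c|^{-w}|D|^{-1/2}$ times a sum of $|c|^r$ roots of unity
(see \cite[Proposition 1.6]{Sh}). Hence
\begin{equation}\label{Weil}
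|\langle\delta_{p,\nu},\delta_{p',\nu'}\rangle|\le|D|^{-1/2}\,|\det(p,p')|^w
\qquad(p'\ne\pm p).
\end{equation}
For $|c|=1$ the matrix is the finite Fourier transform on $D$, multiplied on both
sides by unitary diagonal matrices.

For an even $\Gamma_1$-invariant function on $\cP$ we denote by $\Av$ its mean over
the cusps of $\Gamma_1$, each cusp being weighted by its width. The area of
$\Gamma_1\backslash\HH$ is $\pi/3$ times the sum of the widths. Put
$$
x_p=\max\{b^{-2}\ :\ \pr(v)=bp\ne0\text{ for a normal }v\},
$$
with $x_p=0$ if there is no such normal. Let $m_{p,\nu}\ge0$ be the order in $q$ of
the pole of $h_{p,\nu}$ at infinity. Proposition \ref{spectral} for $F_p$ says that
$\hat\mu_\alpha(1)$ is the coefficient of $q^{-\alpha^2/2}$ in $h_{p,l}$. Therefore
\begin{equation}\label{pole}
m_{p,\nu}\le x_p/2 .
\end{equation}
We measure the polar part of $\phi$ by
\begin{equation}\label{S}
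S(\phi)=\Av\Bigl(|D|^{-1/2}\sum_{\nu\in D}m_{p,\nu}^{\,w+1}\Bigr).
\end{equation}
This number depends only on which polar coefficients are non-zero.

\begin{proposition}\label{k-S}
We have $\displaystyle k\ge\frac{12\,(2\pi)^w}{\Gamma(w+2)}\,S(\phi)$.
\end{proposition}

\begin{proof}
Put $o(u)=\rho_{W(u)}(1,u,\frac12u^2)$. Let $\lambda>0$ be such that
$Y=(1,u,\frac12u^2+\lambda)$ lies in a chamber $W$. Lemma \ref{product} gives
$$
0\le\rho_W(Y)=o(u)+C\lambda-\sum_{\alpha=(a,l,1)}\hat\mu_\alpha(0)\,(-\alpha(Y))_+ ,
$$
where $x_+=\max(x,0)$. Let $p=(0,1)$. If $m_{p,\nu}>0$, then each $l\in\nu+L$ gives
a wall with $\alpha^2=2m_{p,\nu}$. We keep only these walls, use (\ref{sphere}) and
(\ref{density}), and let $\lambda$ tend to $0$. The result is
$$
o(u)\ge\sum_{\nu\in D}\ \sum_{l\in\nu+L}\bigl(m_{p,\nu}-\tfrac12(l+u)^2\bigr)_+ .
$$
The torus $K_\RR/L$ has volume $|D|^{1/2}$, and the integral of $(m-\frac12u^2)_+$
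over $K_\RR$ is $(2\pi)^wm^{w+1}/\Gamma(w+2)$. So the mean $o_p$ of $o(u)$ over the
torus satisfies
$$
o_p\ge\frac{(2\pi)^w}{\Gamma(w+2)}\,|D|^{-1/2}\sum_\nu m_{p,\nu}^{\,w+1}.
$$
Using $F_p$ we define $o_p$ and obtain this inequality for every $p\in\cP$.

It remains to show that $\Av(o_p)\le k/12$. Let $G(\tau)$ be the mean of
$$
\tfrac k2\log y+\log|\Theta(\tau,u\tau+u')|-\pi Cy\,u^2
$$
over $u,u'\in K_\RR/L$. The function $G$ is $\Gamma_1$-invariant, and the function
attached in the same way to $F_p$ takes the value $G(\tau)$ at $\tau_p$.
Since $G-\frac k2\log y$ is subharmonic, the hyperbolic Laplacian of $G$ is at least
$-k/2$ as a distribution. The terms of (\ref{log}) for $W(u)$ which do not involve
$\omega$ give $\log\Theta$. Hence the mean of $G$ over the horocycle
$y_p=\text{const}$ equals $-2\pi o_py_p+\frac k2\log y_p$ up to an additive constant.
Green's formula on $\Gamma_1\backslash\HH$ now gives
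$-2\pi\Av(o_p)\ge-\frac k2\cdot\frac\pi3$.
\end{proof}

\noindent
{\bf Examples.} For $\Delta_5$ the form $\phi$ is the weak Jacobi form $\phi_{0,1}$.
Here $|D|=2$ and there is one pole, of order $1/4$. The proposition gives $k\ge2$.
For $\Phi_{12}$ we have $|D|=1$ and $h=1/\Delta$, and it gives
$k\ge12(2\pi)^{12}/13!=7.29\ldots$\,.

\section{Jacobi forms of weight $0$ and the least weight}

In this section we show that the polar part of a Jacobi form of weight $0$ cannot be
sparse. The proof uses only the theta decomposition, together with (\ref{bases}) and
(\ref{Weil}).

\begin{theorem}\label{uncertainty}
Let $r\ge3$. Let $\phi\ne0$ be holomorphic on $\HH\times K_\CC$, and assume that
$\phi\,\ee(\omega)$ is invariant under a subgroup $\Gamma_1$ of finite index in
$\SL_2(\ZZ)$ and under the Heisenberg translations by $L\tau+L$. Assume that the
orders $m_{p,\nu}$ are finite. Then
$$
S(\phi)\ge\frac{\pi w}{3e^2(w+2)}\,\log\cosh\Bigl(\frac1{w+1}\Bigr)\,
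\Bigl(\frac{w-1}{4\pi}\Bigr)^{w+1}.
$$
\end{theorem}

If $h$ had no poles, then $\log(y^{-w/2}\|h\|)$ would be an invariant strictly
subharmonic function bounded from above, which is impossible. We shall change the norm
in the polar directions so that $h$ becomes bounded. When there are few polar
directions, they are almost orthogonal, and the change does little harm to
subharmonicity.

\begin{proof}
Put $s=w-1$ and $\varepsilon=2/(w+1)$. The index $\kappa=(p,\nu)$ runs over the pairs
with $p\in\cP/\pm1$ and $m_\kappa>0$. We define functions on $\HH$ by
$$
t_\kappa=\frac{4\pi m_\kappa y_p}s,\qquad H_\kappa=|D|^{-1/2}y_p^{-w},\qquad
H=\sum_{\kappa:\ e^\varepsilon t_\kappa\ge1}e^\varepsilon t_\kappa H_\kappa .
$$
The sum is locally finite and $\Gamma_1$-invariant. For
$y_0=se^{-\varepsilon}/(4\pi m_\kappa)$ we have
$\int_{y_0}^\infty(y/y_0)\,y^{-w-2}dy=y_0^{-w-1}/w$. By unfolding, the mean of $H$
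over $\Gamma_1\backslash\HH$ is
\begin{equation}\label{meanH}
\overline H=\frac{3e^2}{\pi w}\Bigl(\frac{4\pi}s\Bigr)^{w+1}S(\phi).
\end{equation}
So we have to prove that $(w+2)\overline H\ge\log\cosh(\varepsilon/2)$.
\smallskip

{\bf 1.} {\it Almost orthogonality.} We have $\det(p,p')^2\,y_py_{p'}\le1$.
Hence (\ref{Weil}) gives
$|\langle\delta_\kappa,\delta_{\kappa'}\rangle|\le(H_\kappa H_{\kappa'})^{1/2}$ for
$\kappa\ne\kappa'$, at every point of $\HH$. For a finite set $A$ of indices the Gram
matrix $G_A$ of the vectors $\delta_\kappa$, $\kappa\in A$, therefore satisfies
\begin{equation}\label{Gram}
\|G_A-1\|\le\sum_{\kappa\in A}H_\kappa(\tau)\qquad\text{for every }\tau\in\HH
\end{equation}
in the operator norm.
\smallskip

{\bf 2.} {\it The new norm.} Put $\psi_\kappa=\frac s2(t_\kappa-1-\log t_\kappa)$ where
$t_\kappa\ge1$, and $\psi_\kappa=0$ elsewhere. For a linear form $\xi$ on $\CC^D$ we set
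$$
\|\xi\|_\tau^2=\|\xi\|^2+\sum_\kappa\bigl(e^{2\psi_\kappa(\tau)}-1\bigr)
|\xi(\delta_\kappa)|^2,\qquad
U(\tau)=\log\max_{\xi\ne0}\frac{|\xi(h(\tau))|}{\|\xi\|_\tau}-\frac w2\log y .
$$
The function $U$ is $\Gamma_1$-invariant, locally bounded above, and finite outside
the zeros of $h$. We have $\|\xi\|\le\|\xi\|_\tau$ and
$|\xi(\delta_\kappa)|\le e^{-\psi_\kappa}\|\xi\|_\tau$. As $y_p\to\infty$, the products
$e^{-\psi_\kappa}|h_\kappa(\tau_p)|$ with $\kappa=(p,\nu)$ are $O(y_p^{s/2})$, and the
other $h_{p,\nu}$ are bounded. By (\ref{bases}) we get $e^U=O(y_p^{(s-w)/2})$.
Thus {\it $U$ is bounded above on $\HH$}.
\smallskip

{\bf 3.} {\it The mean value inequality.} Let $\mathcal Mf(\tau)$ be the mean of $f$
over the hyperbolic circle of radius $\varepsilon$ with centre $\tau$. Put
$g=\log\cosh(\varepsilon/2)$. The function $2\log\cosh(\mathrm{dist}(\cdot,\tau)/2)$
has Laplacian $1$, and so does $-\log y$. Hence $\mathcal M\log y=\log y-2g$, and the
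same holds for $\log y_p$. The function $\psi_\kappa+\frac s2\log y_p$ is concave in
$y_p$, hence superharmonic. Therefore
\begin{equation}\label{psi}
\mathcal M\psi_\kappa\le\psi_\kappa+sg .
\end{equation}
We claim that
\begin{equation}\label{submean}
\mathcal MU\ge U+g-(w+2)H .
\end{equation}

Fix $\tau_0$ with $h(\tau_0)\ne0$, and write $H_0=H(\tau_0)$. Put
$$
T=\max(1,2H_0),\qquad A=\{\kappa:\ e^\varepsilon t_\kappa(\tau_0)\ge T\},\qquad
\beta=\sum_{\kappa\in A}H_\kappa(\tau_0).
$$
Then $\beta\le H_0/T=\min(H_0,\frac12)$. By (\ref{Gram}) the vectors $\delta_\kappa$,
$\kappa\in A$, are linearly independent. Let $E$ be their span, and let
$\delta_\kappa^*$ be the dual linear forms, extended by zero on $E^\perp$. Every $\xi$
can be written as $\xi^0+\sum_{\kappa\in A}\xi(\delta_\kappa)\delta_\kappa^*$ with
$\xi^0|_E=0$. Put
$$
N_\tau(\xi)=\|\xi^0\|^2+\sum_{\kappa\in A}e^{2\psi_\kappa(\tau)}|\xi(\delta_\kappa)|^2 .
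$$
The eigenvalues of $G_A$ lie in $[1-\beta,1+\beta]$, so
\begin{equation}\label{compare}
\frac{N_\tau(\xi)}{1+\beta}\le
\|\xi\|^2+\sum_{\kappa\in A}\bigl(e^{2\psi_\kappa(\tau)}-1\bigr)|\xi(\delta_\kappa)|^2
\le\frac{N_\tau(\xi)}{1-\beta}.
\end{equation}

Let $\tau$ lie on the circle of radius $\varepsilon$ around $\tau_0$. For
$\kappa\notin A$ we have $t_\kappa(\tau)\le e^\varepsilon t_\kappa(\tau_0)<T$.
If $H_0\le\frac12$, then $\psi_\kappa(\tau)=0$ for all these $\kappa$.
If $H_0>\frac12$, then $e^{2\psi_\kappa(\tau)}\le e^{2sH_0}$ for these $\kappa$.
Moreover only indices with $e^\varepsilon t_\kappa(\tau_0)\ge1$ contribute to
$\|\xi\|_\tau$, and by (\ref{Gram}) their Gram matrix has norm at most $1+H_0$.
In both cases (\ref{compare}) gives
\begin{equation}\label{upper}
\|\xi\|_\tau^2\le\frac{R}{1-\beta}\,N_\tau(\xi),\qquad
R=\begin{cases}1&\text{if }H_0\le\frac12,\\
1+(1+H_0)e^{2sH_0}&\text{if }H_0>\frac12.\end{cases}
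\end{equation}
Since $\log(2+x)\le2x$ for $x\ge\frac12$, we have $\frac12\log R\le(s+1)H_0$.

Now take $\xi$ with $\|\xi\|_{\tau_0}=1$ at which the maximum in $U(\tau_0)$ is
attained. By (\ref{compare}), $N_{\tau_0}(\xi)\le1+\beta$. For $\kappa\in A$ let
$f_\kappa$ be holomorphic inside the circle and continuous up to it, with
$$
f_\kappa(\tau_0)=0,\qquad
\Re f_\kappa=\mathcal M\psi_\kappa(\tau_0)-\psi_\kappa\quad\text{on the circle}.
$$
It exists because the boundary function is Lipschitz and has mean zero. The linear
form
$$
\xi_\tau=\xi^0+\sum_{\kappa\in A}e^{f_\kappa(\tau)}\xi(\delta_\kappa)\,\delta_\kappa^*
$$
depends holomorphically on $\tau$ and equals $\xi$ at $\tau_0$. On the circle we have
$N_\tau(\xi_\tau)\le e^{2sg}N_{\tau_0}(\xi)$ by (\ref{psi}). So (\ref{upper}) gives
$$
\log\|\xi_\tau\|_\tau\le sg+\frac12\log\frac{1+\beta}{1-\beta}+\frac12\log R
\le sg+(s+3)H_0 .
$$
The function $\log|\xi_\tau(h(\tau))|$ is subharmonic. Using $\xi_\tau$ in the
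definition of $U(\tau)$ and averaging over the circle, we obtain
$$
\mathcal MU(\tau_0)\ge U(\tau_0)+wg-sg-(s+3)H_0 .
$$
This is (\ref{submean}).
\smallskip

{\bf 4.} {\it Integration.} For $a>0$ the function $U_a=\max(U,-a)$ is bounded and
invariant. So $\mathcal MU_a-U_a$ has integral zero over $\Gamma_1\backslash\HH$.
This difference is non-negative where $U\le-a$. By (\ref{submean}) it is at least
$g-(w+2)H$ where $U>-a$. Letting $a\to\infty$ we get $g\le(w+2)\overline H$.
\end{proof}

We now recall the forms $B_j$. Write $\Delta^{-j}=\sum_if(i)q^i$, and let $M$ be an
even unimodular lattice of signature $(24j+2,2)$. By \cite[Theorem 10.1]{B1} or
\cite[Theorem 13.3]{B2} there is a modular form $B_j$ of weight $f(0)/2$ for
$\Orth^+(M)$, with a character, whose divisor is given by
\begin{equation}\label{Bj}
\mult(v)=\sum_{a\ge1}f(-a^2v^2/2)\qquad(v\in M\text{ primitive},\ v^2>0).
\end{equation}
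It is holomorphic because all $f(i)$ are non-negative.
\medskip

\noindent
{\bf Proof of Theorem \ref{weight}.}
Let $F$ be special of weight $k$. For $3\le n\le100$ the lower bound follows from
$k\ge n/2-1$. Indeed, $\frac1{30}n^{-5/2}(e/2)^{n/2}$ is a convex function of $n$, and
it is less than $n/2-1$ for $n=3$ and $n=100$.

Let $n>100$ and $N=n/2=w+1$. The space $V$ contains an isotropic plane.
Proposition \ref{k-S} and Theorem \ref{uncertainty} give
$$
k\ge\frac2{e^2}\cdot\frac{N-1}{N+1}\cdot\log\cosh\Bigl(\frac1N\Bigr)\cdot
\frac{(N-2)^N}{2^N\,\Gamma(N+1)} .
$$
For $N\ge50$ we have $\frac{N-1}{N+1}>0.96$, $\log\cosh(1/N)>0.499N^{-2}$,
$(1-2/N)^N>0.129$ and $\Gamma(N+1)<1.002\sqrt{2\pi N}\,(N/e)^N$. Hence
$$
k>0.0066\,N^{-5/2}(e/2)^N>\tfrac1{30}\,n^{-5/2}(e/2)^{n/2}.
$$
The last expression exceeds $n$ for $n\ge135$.

For the upper bound take $j=\lceil(n-2)/24\rceil$. Write $M$ as the sum of two
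hyperbolic planes and a definite lattice $\Lambda$. Choose a rational subspace
$K\subset\Lambda\otimes\QQ$ of dimension $n-2$ which is not orthogonal to any of the
finitely many non-zero vectors of $\Lambda$ of norm at most $2j$. By (\ref{Bj}) the
restriction of $B_j$ to the domain of $\QQ^4\oplus K$ is not zero. It is a special form
of weight $f(0)/2$. Positivity of the coefficients gives
$f(0)\le\eta(i\pi/6)^{-24j}$, and
$$
\eta(i\pi/6)^{-1}=\sqrt{\pi e/6}\,\prod_{a\ge1}(1-e^{-12a})^{-1}<1.1931 .
$$
Since $24j\le n+21$ and $1.1931^{21}<42$, the theorem follows.\qed

\section{Classification of the forms with the simplest divisor}

We need the fact that a packing of horodiscs has density at most $3/\pi$, together with
the case of equality. The bound is due to L.~Fejes T\'oth (see also \cite{Bo}).
We include a short proof of the version we use. Two vectors in $\RR^2$ are called
{\it adjacent} if their determinant is $\pm1$.

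\begin{lemma}\label{horo}
Let $p\mapsto a_p\ge0$ be an even $\Gamma_1$-invariant function on $\cP$ such that
$a_pa_{p'}\le\det(p,p')^2$ for $p'\ne\pm p$. Then $\Av(a_p)\le1$. If equality holds, then
all $a_p$ are positive, and the vectors $p/\sqrt{a_p}$ are the primitive vectors of a
lattice of covolume $1$ which is proportional to a lattice in $\QQ^2$.
\end{lemma}

\begin{proof}
We may assume that $P=\{p/\sqrt{a_p}:a_p>0\}$ is not empty. Divide $\HH$ into cells
according to which of the functions $a_py_p$ is largest. Fix $p$ with $a_p>0$ and use
the coordinate $a_p\tau_p=x+iy$. In this coordinate the stabilizer of the cusp has
period $a_p$ times the width. The vector $p/\sqrt{a_p}$ becomes $(0,1)$. The vectors of
$P$ not proportional to it become $\pm(1,-x_i)/R_i$, where
$$
0<R_i\le1,\qquad |x_i-x_{i'}|\ge R_iR_{i'}\ge R_i+R_{i'}-1\quad(i\ne i').
$$
The cell of $p$ is the region $y\ge y_0(x)$ above the semicircles with centres $x_i$ and
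radii $R_i$.

For $R_i>\sqrt3/2$ let $I_i$ be the interval $|x-x_i|\le R_i-\frac12$. These intervals
have disjoint interiors. Outside $I_i$ the square of the height of the $i$-th semicircle
is at most $R_i-\frac14\le\frac34$. So outside all the intervals
$1/y_0\ge2/\sqrt3>\pi/3$. On $I_i$ write $x=x_i+(2R_i-1)t$ with $|t|\le\frac12$. Then
$$
y_0^2\le\max\bigl(\tfrac34,\ R_i^2-(2R_i-1)^2t^2\bigr)\le1-t^2 ,
$$
as one checks at $t^2=0$ and $t^2=\frac14$. Hence the mean of $1/y_0$ over $I_i$ is at
least $\int_{-1/2}^{1/2}(1-t^2)^{-1/2}dt=\pi/3$, with equality only if $R_i=1$.
The area of the cell modulo the stabilizer is the integral of $1/y_0$ over a period.
Summing over the cusps we obtain $\Av(a_p)\le1$.

In the case of equality the intervals cover $\RR$ and all of them have $R_i=1$, in every
cell. So $P$ contains an adjacent pair, and it contains the sum and the difference of
each of its adjacent pairs. By the Euclidean algorithm it contains all primitive vectors
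of the lattice spanned by such a pair. The two basis vectors and their sum have rational
directions, so this lattice is proportional to a rational one. Its primitive vectors
exhaust the rational directions, hence they exhaust $P$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{gap}.}
By (\ref{Bj}) the divisor of $B_j$ is defined by vectors of $M$ of norm at most $2j$.
So $\Sigma(B_j)$ misses the interval $(0,\frac1{2j})$, whose length is $12/r$.
Now let $F$ be any special form, and suppose that $\Sigma(F)$ misses an open interval of
length $g$.
\smallskip

{\bf 1.} {\it The inequality.} Let $v$ and $v'$ be normals such that $\pr(v)$ and
$\pr(v')$ are linearly independent. Apply Proposition \ref{spectral} and Lemma \ref{comb}
to $F_p$, where $p$ is proportional to $\pr(v)$. We see that the numbers $t$ for which
$v^t$ is a normal meet every closed interval of length $1$. By (\ref{shift}) this forces
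$|\det(\pr(v),\pr(v'))|\ge g$. Thus $a_p=gx_p$ satisfies the hypothesis of
Lemma \ref{horo}, and $\Av(x_p)\le1/g$.

On the other hand, take $\nu$ with $h_\nu\ne0$. A power of $\eta^rh_\nu$ is a modular
function for a subgroup of finite index in $\Gamma_1$, and it has no poles in $\HH$.
By (\ref{bases}) and (\ref{pole}) the order of $\eta^rh_\nu$ at the cusp $p$ is at least
$r/24-x_p/2$. The valence formula gives $\Av(x_p)\ge r/12$. Hence $g\le12/r$.
Since $\Sigma(F)$ is closed, the first claim of the theorem follows.
\smallskip

{\bf 2.} {\it The form $\phi$ in the case of equality.} From now on $g=12/r$. We put
$j=r/24$; at present this is only a rational number. Equality holds in Lemma \ref{horo}
for every choice of coordinates. By a rational change of basis in $J$, followed by the
normalization $t_0=1$, we make the lattice of that lemma proportional to $\ZZ^2$.
It is then equal to $\ZZ^2$, so
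\begin{equation}\label{normal}
t_0=1,\qquad x_p=2j\quad\text{for all }p\in\cP.
\end{equation}
The functions $\eta^rh_{p,\nu}$ have weight $0$ and no poles at any cusp. So they are
constants $\sigma_p(\nu)$, and
\begin{equation}\label{phi}
\phi_p=\eta^{-r}\sum_{l\in L^\vee}\sigma_p(l)\,\ee\bigl(\tfrac12l^2\tau+(l,z)\bigr).
\end{equation}
By (\ref{bases}), for adjacent $p$ and $p'$ the function $\sigma_{p'}$ is obtained from
$\sigma_p$ by the finite Fourier transform and by multiplications by functions of absolute
value $1$.

Let $T_p$ be the set of $v\in V$ with $v^2=2j$, $\pr(v)=p$ and $\mult(v)>0$. It is not
empty. The inner products of vectors of norm $2j$ with $\mult(v)>0$ avoid an interval
$I=(\vartheta,\vartheta+1)$, and by symmetry they avoid $-I$. Let $v\in T_p$ and
$v'\in T_{p'}$ with $p$ and $p'$ adjacent. By (\ref{shift}) and the second part of
Lemma \ref{comb}, we have $v^t\in T_p$ exactly for $t\in\ZZ$, and all these vectors have
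the same multiplicity. It follows that
\begin{equation}\label{theta}
(v,v')\in\vartheta+\ZZ .
\end{equation}
Replacing $v'$ by $-v'$ we get $2\vartheta\in\ZZ$. Proposition \ref{spectral} shows that
the set $X_p$ of components $l$ of the vectors of $T_p$ is the support of $\sigma_p$, and
that $|\sigma_p(l)|=\mult(v)$.
\smallskip

{\bf 3.} {\it A unimodular lattice in $K$.} Let $\Lambda_p$ be generated by the
differences of elements of $X_p$. Then $L\subset\Lambda_p\subset L^\vee$. The difference of
two vectors of $T_p$ lies in $J^\perp$, where the inner product is that of the components
$l$. So (\ref{theta}) gives $\Lambda_{p'}\subset\Lambda_p^\vee$ for adjacent $p$ and $p'$.
The supports of a non-zero function on $D$ and of its Fourier transform have sizes whose
product is at least $|D|$ (see \cite{DS}; this follows from the Cauchy--Schwarz inequality).
Hence
$$
|D|\le|X_p/L|\cdot|X_{p'}/L|\le|\Lambda_p/L|\cdot|\Lambda_p^\vee/L|=|D| .
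$$
So $X_p$ is a coset of $\Lambda_p$, and $\Lambda_{p'}=\Lambda_p^\vee$. The three vectors
$p$, $p'$, $p+p'$ are pairwise adjacent. It follows that all $\Lambda_p$ are equal to one
unimodular lattice $\Lambda$. The Fourier transform of a function supported on a coset of
$\Lambda/L$ has constant absolute value on the cosets of $\Lambda/L$. Together with
Parseval's identity this shows that all vectors of all the sets $T_p$ have the same
multiplicity $m$.
\smallskip

{\bf 4.} {\it The lattice $\Lambda$ is even, and $\vartheta$ and $j$ are integers.}
Take $v\in T_p$, $v'\in T_{p'}$ and $v''\in T_{-p-p'}$ with $p$ and $p'$ adjacent.
Their sum lies in $J^\perp$, and its component $\lambda$ in $K$ runs through a coset of
$\Lambda$. Computing its norm by (\ref{theta}) we get
$\lambda^2/2\equiv3j+3\vartheta\pmod1$ on the whole coset. Therefore $\chi=2\lambda$ is a
characteristic vector of $\Lambda$. Such a vector satisfies $\chi^2\equiv r\pmod8$
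(see \cite[Ch.~V]{Se}), so $\lambda^2/2\equiv r/8=3j\pmod1$. Thus $3\vartheta\in\ZZ$, and
hence $\vartheta\in\ZZ$. We have also shown that
\begin{equation}\label{triangle}
X_p+X_{p'}+X_{-p-p'}=\chi/2+\Lambda .
\end{equation}

Let $i\ge2$ be an integer, and take $v_0\in T_{(1,0)}$, $v_i\in T_{(1,i)}$ and
$v'\in T_{(0,1)}$. The vector $v_i-v_0-iv'$ lies in $J^\perp$. By (\ref{triangle}) its
component $\lambda$ runs through $i\chi/2+\Lambda$. Computing its norm we find
$$
(v_0,v_i)\equiv(2+i^2)j-\lambda^2/2\pmod i .
$$
By (\ref{shift}) every number in this residue class is an inner product, so the whole
class avoids $I$ and $-I$. For $i=2$ we use $(I\cup-I)+2\ZZ=\RR\setminus\ZZ$. It gives
$6j-\lambda^2/2\in\ZZ$ for all $\lambda\in\Lambda$. So $6j\in\ZZ$, the lattice $\Lambda$ is
even, and $\chi/2\in\Lambda$. For $i=3$ we note that $\lambda^2/2$ takes all values modulo
$3$, because $\Lambda$ is even unimodular and so has rank at least $8$. Hence all of
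$11j+\ZZ$ avoids $I$. Therefore $11j\in\ZZ$, and $j\in\ZZ$.
\smallskip

{\bf 5.} {\it A unimodular lattice in $V$.} Let $M$ be generated by $T_{(1,0)}$ and
$T_{(0,1)}$. Two vectors of the same set $T_p$ with components $l$ and $l'$ have inner
product $2j-(l-l')^2/2\in\ZZ$. With (\ref{theta}) this shows that $M$ is even.
The differences $v^1-v$ give the two standard basis vectors of $J$, and other differences
give vectors of $J^\perp$ which lift a basis of $\Lambda$. Add one vector of $T_{(1,0)}$ and
one of $T_{(0,1)}$. The resulting $n+2$ vectors have Gram determinant $\pm1$. So they are a
basis of $M$, and $M$ is unimodular.

The same argument applies to any adjacent pair $p,p'$. By (\ref{theta}) the set
$T_{p\pm p'}$ has integral inner products with the lattice of this pair, so it is contained
in that lattice. By the Euclidean algorithm all $T_p$ lie in $M$. Conversely, let $v\in M$
have norm $2j$ and $\pr(v)=p\in\cP$. There is $v'\in T_p$ with the same component $l$.
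Then $v-v'\in M\cap J$, and the equality of the norms gives $v=(v')^t$ with $t\in\ZZ$.
Thus
\begin{equation}\label{Tp}
T_p=\{v\in M:\ v^2=2j,\ \pr(v)=p\}.
\end{equation}
In particular, if $c_0\in M\cap J$, then every $v\in M$ with $v^2=2j$ and $(v,c_0)=1$ has
multiplicity $m$.
\smallskip

{\bf 6.} {\it Independence of the cusp.} Another isotropic plane $J'$ gives in the same way
a multiplicity $m'$ and a lattice, which is even unimodular for a multiple of the quadratic
form. Multiplying it by a real number we get an even unimodular lattice $M'\subset V_\RR$.
We show that $M'=M$ and $m'=m$. Any line in $J$ is orthogonal to a line in $J'$. So there is
an isotropic plane meeting both $J$ and $J'$, and we may assume that $J\cap J'$ is a line.

Let $c_0$ and $\lambda c_0$ with $\lambda>0$ generate the intersections of this line with $M$
and with $M'$. Write the vectors of $M$ as $[c,\alpha,d]$ with norm $\alpha^2+2cd$, where
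$c=(v,c_0)$ and $\alpha$ lies in an even unimodular lattice $M_0$ of signature $(n-1,1)$.
The vectors $v(\alpha)=[1,\alpha,j-\alpha^2/2]$ have multiplicity $m$. They generate $M$,
since
$$
v(\alpha_1+\alpha_2)-v(\alpha_1)-v(\alpha_2)+v(0)=-(\alpha_1,\alpha_2)\,c_0 .
$$
Each of the corresponding generators of $M'$ has the form
$v'=\lambda^{-1}[1,\alpha',j\lambda^2-\alpha'^2/2]$ with $\alpha'\in M_0\otimes\RR$, and
$$
(v(\alpha),v')=\lambda^{-1}\bigl(j+j\lambda^2-\tfrac12(\alpha-\alpha')^2\bigr).
$$
Let $\rho\in M_0$ be primitive and isotropic. On $\alpha+\ZZ\rho$ these inner products form
an arithmetic progression with step $\lambda^{-1}|(\alpha-\alpha',\rho)|$. The progression
avoids $I$, so its step is $0$ or at least $1$. The number $(\alpha,\rho)$ can be any integer.
Choosing it so that $0<|(\alpha-\alpha',\rho)|\le1$ we get $\lambda\le1$. By symmetry
$\lambda=1$. Then $(\alpha',\rho)$ must be an integer. The primitive isotropic vectors generate
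$M_0$, because $M_0$ contains a hyperbolic plane. So $\alpha'\in M_0$ and $v'=v(\alpha')$.
This proves that $M'=M$ and $m'=m$.
\smallskip

{\bf 7.} {\it The identity $F=\mathrm{const}\cdot B_j^m$.} Let $B_j$ be the product attached to
$M$. By the Koecher principle it is enough to show that $F/B_j^m$ has empty divisor. Suppose not,
and choose a primitive $v_0\in M$ of maximal norm $2i$ such that $v_0^\perp$ is a component.
By the Eichler criterion, $\Orth^+(M)$ is transitive on primitive vectors of a given norm
(see \cite[Proposition 3.3]{GHS2}). So there are coordinates in which $M=\ZZ^4\oplus\Lambda$ and
$v_0=(0,\alpha,0)$ with $\alpha=(-i,0,1)$. Let $J$ be the plane belonging to these coordinates.

In the coordinates chosen for $J$ in Step 2 we have $\pr(M)=\ZZ^2$, and the translation
$\omega\mapsto\omega+1$ acts by $v\mapsto v+(v,c_1)c_2-(v,c_2)c_1$ for a basis $c_1,c_2$ of
$M\cap J$. The same is true in the present coordinates. So they also satisfy (\ref{normal}), and
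hence (\ref{phi}) and (\ref{Tp}). By Proposition \ref{spectral} we get
$$
\phi=m\,\Delta^{-j}\sum_{l\in\Lambda}\ee\bigl(\tfrac12l^2\tau+(l,z)\bigr).
$$
Therefore the measure $\mu_\alpha$ of $F$ has $\hat\mu_\alpha(t)=0$ for $0<t<1$ and
$\hat\mu_\alpha(1)=mf(-i)$. By (\ref{Bj}) the corresponding measure of $B_j^m$ is the sum over
$a\ge1$ of $mf(-a^2i)$ times the counting measure on $a^{-1}\ZZ$. It has the same Fourier
coefficients for $0<t\le1$. Let $\mu$ be the difference of the two measures. By the maximality of
$i$ it is supported on $\ZZ$, so $\hat\mu$ has period $1$. Hence $\mu=0$. This contradicts the
choice of $v_0$.\qed
\medskip

\noindent
{\bf Proof of Corollary \ref{26}.}
We may assume that $n\ge5$. Two distinct divisors $v^\perp$ and $v'^\perp$ meet if and only if
$(v,v')^2<v^2v'^2$. The angle $\varphi$ between them has $\cos2\varphi\in\QQ$. If
$\varphi\in\pi\QQ$, then $2\cos2\varphi$ is also an algebraic integer, so $4\cos^2\varphi\in\ZZ$.
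Thus $\Sigma(F)$ misses $(0,\frac12)$, and we apply Theorem \ref{gap}.\qed
\medskip

We finish by returning to genus $2$. The paramodular group $\Gamma_t$ acts on the sum of two
hyperbolic planes and $\langle2t\rangle$, and it acts by $\pm1$ on the discriminant group
(see \cite{GN}). The diagonal is orthogonal to a generator of $\langle2t\rangle^\vee$, which has
norm $1/(2t)$. Let $F$ be a non-constant modular form for any subgroup of finite index in
$\Gamma_t$, and suppose that it vanishes only on $\Gamma_t$-translates of the diagonal, with
arbitrary multiplicities. Then $\Sigma(F)\subset\pm1+2t\ZZ$. Theorem \ref{gap} gives $2t-2<12$,
that is, $t\le6$. The dd-modular forms of \cite{GC} realize all $t\le4$.

\end{document}
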